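\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\T}{\mathbb{T}^d}
\newcommand{\R}{\mathbb{R}}
\newcommand{\p}{\partial}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Eh}{E_{\mathrm{hid}}}
\newcommand{\Er}{E_{\mathrm{rel}}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cZ}{\mathcal{Z}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Err}{Err}
\allowdisplaybreaks

\begin{document}

\title[The thin-film equation with nonzero contact angle]
{Weak solutions of the thin-film equation with nonzero contact angle in two and three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

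\begin{abstract}
We construct global weak solutions of the thin-film equation with a prescribed nonzero contact angle on substrates of dimension two and three. The result holds for all initial data of finite energy and for a class of mobilities which includes Darcy flow and Navier slip. The existence results of Otto (Comm.\ PDE~23, 1998), of Bertsch, Giacomelli and Karali (Physica~D~209, 2005) and of Mellet (Comm.\ PDE~40, 2015) are confined to one dimension. Following the approach of Hensel and Stinson to Mullins--Sekerka flow, we encode the contact angle in the first variation of a relaxed capillary energy and obtain a sharp dissipation inequality from De~Giorgi's interpolation. A new estimate for the part of the slope exceeding the contact angle shows that the equation itself needs no relaxation. The relaxed part of the energy lives on the dry set and can be made arbitrarily small. We also prove weak-strong uniqueness: as long as a classical solution exists, every weak solution coincides with it and has no relaxed part.
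\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Context and motivation}
This paper provides a global solution theory for the thin-film equation
\[
\p_t u+\dv\big(M(u)\nabla\Delta u\big)=0
\]
in the regime of partial wetting and in more than one space dimension. The unknown $u\geq0$ is the height of a viscous film on a solid substrate, so the physical dimension is $d=2$. The mobility $M$ vanishes at $u=0$. The contact line $\p\{u>0\}$ is therefore a free boundary, on which the slope of the film has to be prescribed.

In complete wetting the prescribed slope is zero, and weak solutions are well understood. After the work of Bernis and Friedman~\cite{BF}, solutions with zero contact angle were constructed in one dimension in~\cite{BBD,BP} and in higher dimensions in~\cite{DGG,Gruen2004}. The zero angle comes from entropy estimates, which force a power of~$u$ to lie in~$H^2$ across the contact line. A film with a corner at its edge cannot satisfy them.

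Much less is known in partial wetting, where the prescribed slope is positive. Otto~\cite{Otto} constructed global weak solutions for $d=1$ and $M(u)=u$ by minimizing movements in the Wasserstein distance. Bertsch, Giacomelli and Karali~\cite{BGK} and Mellet~\cite{Mellet} treated more general mobilities, again for $d=1$, with the angle attained in a weak sense. Classical solutions were obtained for short times or small data by Kn\"upfer~\cite{Kn2011,Kn2015} and Kn\"upfer and Masmoudi~\cite{KM} in one dimension, and for short times by Degtyarev~\cite{Deg} in higher dimensions. To our knowledge, no global existence result for general data is available when $d\geq2$, for any mobility. We also know of no uniqueness principle for weak solutions with nonzero contact angle.

There are two obstacles. In one dimension, $uu_{xx}-\frac12u_x^2$ is a primitive of $uu_{xxx}$, so the dissipation controls the slope directly. In higher dimensions this quantity becomes a tensor, and only its divergence is controlled. Moreover, the energy contains the wetted area, which is neither convex nor continuous. Along a sequence of approximations, a film may become infinitely thin or break up into ever smaller droplets while keeping its energy.

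The second obstacle resembles the loss of perimeter in interface evolution. For the Mullins--Sekerka flow, Hensel and Stinson~\cite{HS} overcame it by basing the solution concept on two ingredients. One is a sharp energy dissipation inequality, obtained from De~Giorgi's variational interpolation. The other is a formula for the first variation of a relaxed energy, which contains the contact angle. Their solutions were later shown to satisfy weak-strong uniqueness by Fischer, Hensel, Laux and Simon~\cite{FHLS}.

We carry this idea over to the thin-film equation. We prove global existence for $d\in\{2,3\}$ and all data of finite energy (Theorem~\ref{theo:existence}). The first obstacle is removed by an estimate for $(|\nabla u|^2-1)_+$ in terms of the dissipation (Proposition~\ref{prop:slope}), which takes the place of the entropy estimates. We then prove weak-strong uniqueness and stability (Theorem~\ref{theo:uniqueness}), allowing for the logarithmically singular pressure that Navier slip produces at a moving contact line. In particular, the solution concept does select the prescribed angle.

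\subsection{Partial wetting: Strong PDE formulation}
Throughout, $d\in\{2,3\}$, the substrate is the flat torus~$\T$, and
\begin{equation}\label{eq:mobility}
M(z)=z^n+bz^3,\qquad n\in[1,2],\quad b\geq0.
\end{equation}
The case $n=1$, $b=0$ corresponds to Darcy flow, and $n=2$, $b>0$ to Stokes flow with Navier slip. After rescaling height and time, the prescribed slope equals one. With $\nu$ denoting the inner unit normal of $\{u>0\}$, the problem reads
\begin{subequations}\label{eq:strong}
\begin{align}
\p_tu+\dv\big(M(u)\nabla\Delta u\big)&=0&&\text{in }\{u>0\},\label{eq:strong1}\\
|\nabla u|&=1&&\text{on }\p\{u>0\},\label{eq:strong2}\\
M(u)\nabla\Delta u\cdot\nu&=0&&\text{on }\p\{u>0\}.\label{eq:strong3}
\end{align}
\end{subequations}
Regular solutions conserve mass and dissipate the capillary energy
\[
E[u]:=\frac12\int|\nabla u|^2+\frac12\big|\{u>0\}\big|
\quad\text{at the rate}\quad
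\mathcal D[u]:=\int_{\{u>0\}}M(u)|\nabla\Delta u|^2 .
\]
Integrals without a domain are over~$\T$, and $\|\cdot\|_p$ is the norm of $L^p(\T)$. We write $(DB)_{ij}=\p_jB_i$, $(\dv A)_i=\sum_j\p_jA_{ij}$ and $z_\pm=\max\{\pm z,0\}$.

\subsection{Gradient flow perspective for a regular contact line}
Let $B$ be a smooth vector field with flow $\Psi_\tau$, and let $0\leq u\in H^1(\T)$. The mass preserving variation $u_\tau$ is defined by $u_\tau\circ\Psi_\tau=u/\det D\Psi_\tau$. At $\tau=0$ we have
\begin{equation}\label{eq:transport}
\begin{aligned}
\p_\tau(u_\tau\circ\Psi_\tau)&=-u\dv B,\\
\p_\tau\big((\nabla u_\tau)\circ\Psi_\tau\big)&=-L_B\nabla u-u\nabla\dv B,
\qquad L_B:=DB^{\mathsf T}+(\dv B)\,\mathrm{Id}.
\end{aligned}
\end{equation}
Hence the derivative of $E[u_\tau]$ at $\tau=0$ is
\begin{equation}\label{eq:firstVar}
\delta E[u](B)=\int\tfrac12\big(\one_{\{u>0\}}-|\nabla u|^2\big)\dv B-\nabla u\cdot DB\,\nabla u-u\nabla u\cdot\nabla\dv B .
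\end{equation}
If $u$ is smooth up to a smooth contact line, integration by parts gives
\[
\delta E[u](B)=-\int_{\{u>0\}}u\nabla\Delta u\cdot B-\frac12\int_{\p\{u>0\}}\big(1-|\nabla u|^2\big)B\cdot\nu\,d\mathcal H^{d-1}.
\]
Thus \eqref{eq:strong2} is equivalent to
\begin{equation}\label{eq:angleExact}
\delta E[u](B)=-\int_{\{u>0\}}u\nabla\Delta u\cdot B\qquad\text{for all }B,
\end{equation}
and this identity makes sense without any regularity of the contact line.

Now consider a regular evolution with $\p_tu+\dv j=0$ which satisfies~\eqref{eq:strong2} and has no flux through the contact line. Then
\[
\frac{d}{dt}E[u]+\frac12\int_{\{u>0\}}\frac{|j|^2}{M(u)}+\frac12\mathcal D[u]=\frac12\int_{\{u>0\}}\frac{|j-M(u)\nabla\Delta u|^2}{M(u)} .
\]
This is De~Giorgi's description of~\eqref{eq:strong} as a gradient flow. In an implicit time discretization, comparison with the previous step yields only the first half of the dissipation. The variational interpolation supplies the second half, and the uniqueness proof needs both.

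\section{Main results and relation to earlier work}
We state the solution concept and the existence theorem in Subsection~\ref{subsec:weak}, and the uniqueness theorem in Subsection~\ref{subsec:further}. Subsection~\ref{subsec:relation} discusses the origin of the methods and the limits of the results.

\subsection{Weak formulation and existence result}\label{subsec:weak}
The role of the varifold in~\cite{HS} is played by two bounded functions $\theta$ and~$R$ on the dry set $\{u=0\}$. They record the area fraction and the second moments of the slope of liquid whose height has vanished in a limit. We call them the \emph{hidden part} of the film. For $n=2$ the hidden part may experience friction, which is described by a vector field~$g$.

\begin{definition}[Weak solutions]\label{def:weak}
Let $0\leq u_0\in H^1(\T)$. A quadruple $(u,\theta,R,g)$ of measurable functions on $\T\times(0,\infty)$ is a \emph{weak solution of~\eqref{eq:strong} with initial datum $u_0$} if the following holds.
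\begin{itemize}[leftmargin=0.8cm]
\item[i)] \emph{(Structure and compatibility)} We have $u\geq0$, $u(0)=u_0$ and
\[
u\in L^\infty(0,\infty;H^1)\cap C([0,\infty);L^2),\qquad \|M(u)\|_\infty\in L^1_{\mathrm{loc}}([0,\infty)).
\]
For almost every $t$, the function $u(t)$ is continuous and lies in $H^3_{\mathrm{loc}}(\{u(t)>0\})$. The matrix $R$ is symmetric and positive semidefinite, and
\[
\tr R\leq\theta\leq\one_{\{u=0\}}.
\]
The field $g$ is square integrable, and $g=0$ if $n<2$.
\item[ii)] \emph{(Thin-film equation)} For all $\zeta\in C^\infty_c(\T\times[0,\infty))$,
\begin{equation}\label{eq:weakPDE}
\int_0^\infty\!\!\int u\,\p_t\zeta+\int_0^\infty\!\!\int_{\{u>0\}}M(u)\nabla\Delta u\cdot\nabla\zeta=-\int u_0\,\zeta(\cdot,0).
\end{equation}
\item[iii)] \emph{(Contact angle)} For almost every $t$ and all $B\in C^2(\T;\R^d)$,
\begin{equation}\label{eq:weakAngle}
\begin{aligned}
&\delta E[u](B)+\int\tfrac12(\theta-\tr R)\dv B-R:DB\\
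&\qquad=-\int_{\{u>0\}}u\nabla\Delta u\cdot B-\int\sqrt\theta\,g\cdot B .
\end{aligned}
\end{equation}
\item[iv)] \emph{(Sharp energy dissipation)} With $\Eh:=\frac12\int(\theta+\tr R)$, for almost every $T>0$,
\begin{equation}\label{eq:EDI}
E[u(T)]+\Eh(T)+\int_0^T\mathcal D[u]+\frac12\|g\|_2^2\,dt\leq E[u_0].
\end{equation}
\end{itemize}
\end{definition}

The hidden part does not enter~\eqref{eq:weakPDE}. On any open set where $\theta=0$, condition~\eqref{eq:weakAngle} reduces to~\eqref{eq:angleExact}.

\begin{theorem}[Global existence]\label{theo:existence}
Let $d\in\{2,3\}$, let $M$ be as in~\eqref{eq:mobility}, and let $0\leq u_0\in H^1(\T)$. Then there is a weak solution of~\eqref{eq:strong} with initial datum~$u_0$ which satisfies, for every $T<\infty$,
\begin{equation}\label{eq:extra}
\int_0^T\|u\|_{W^{1,4}}^3+\bigg(\int_{\{u>0\}}\frac{(|\nabla u|^2-1)_+^2}{u^2}\bigg)^{3/4}dt<\infty .
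\end{equation}
Given $\varepsilon>0$, the solution can be chosen such that $\Eh(t)\leq\varepsilon$ for almost every $t>0$.
\end{theorem}

The second term in~\eqref{eq:extra} says, in an integral sense, that the slope at the contact line does not exceed one, whatever the hidden part may be. It stems from the following inequality.

\begin{proposition}[Estimate for the excess slope]\label{prop:slope}
Let $v\geq0$ be Lipschitz on~$\T$ with $v\in H^3_{\mathrm{loc}}(\{v>0\})$, so that $v\in C^1(\{v>0\})$. If $v$ has zeros, assume that
\begin{equation}\label{eq:limsup}
\limsup_{v(x)>0,\ \dist(x,\{v=0\})\to0}|\nabla v(x)|\leq1 .
\end{equation}
Then $F_v:=(|\nabla v|^2-1)_+$ satisfies
\begin{equation}\label{eq:slope}
\int|\nabla F_v|^2+\int_{\{v>0\}}\frac{F_v^2}{v^2}\leq C(d)\int_{\{v>0\}}v^2|\nabla\Delta v|^2 .
\end{equation}
In particular, $F_v\in H^1(\T)$ if the right-hand side is finite.
\end{proposition}

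\subsection{Weak-strong uniqueness and stability}\label{subsec:further}
For $n>1$, solutions are not smooth up to a moving contact line. In terms of the distance $s$ to the contact line, the expansion of the height contains a term $s^{4-n}$ if $n<2$, and a term $s^2\log s$ if $n=2$; see~\cite{Kn2011,Kn2015}. Our notion of classical solution allows for these terms.

Let $(\Omega(t))_{t\in[0,T_*]}$ be a smoothly evolving family of smooth open subsets of~$\T$ with nonempty boundaries~$\Gamma(t)$. Let $s(\cdot,t)$ be the signed distance to $\Gamma(t)$, positive in~$\Omega(t)$. For small $r>0$, points of the collar $\{|s|<r\}$ are written as $x=y+s\nu(y,t)$, where $(y,t)$ belongs to the compact manifold $\Gamma:=\bigcup_t\Gamma(t)\times\{t\}$. For $\mu\in\R$, let $\cS^\mu$ be the class of smooth functions $\phi$ on $\Gamma\times(0,r)$ such that
\[
\sup\,s^{-\mu}\big|(s\p_s)^kZ_1\cdots Z_l\phi\big|<\infty
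\]
for all $k,l\geq0$ and all smooth vector fields $Z_1,\dots,Z_l$ on~$\Gamma$. For vectors and matrices this is understood componentwise.

\begin{definition}[Classical solutions]\label{def:classical}
A function $\bar u$ on $\T\times[0,T_*]$ is a \emph{classical solution of~\eqref{eq:strong}} if it vanishes outside $\bigcup_t\Omega(t)\times\{t\}$, is a smooth positive solution of~\eqref{eq:strong1} in this set, and satisfies
\[
\bar u-s\in\cS^{7/4},\qquad \bar v:=\frac{M(\bar u)}{\bar u}\nabla\Delta\bar u\in\cS^0 .
\]
\end{definition}

The first condition implies~\eqref{eq:strong2}. The second says that the velocity of the liquid is bounded, and it implies~\eqref{eq:strong3}.

We fix a signed extension $U\in C^1(\T\times[0,T_*])$ of~$\bar u$ as follows. In $\Omega(t)$ we put $U=\bar u$. Outside $\overline{\Omega(t)}$, the function $U$ is smooth, negative, and equal to~$s$ near~$\Gamma(t)$. The distance from a film~$u$ to~$\bar u$ is measured by
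\[
\Err(t):=\int_{\{u>0\}}|\nabla(u-U)|^2+\int|u-\bar u|^2+\int_{\{u>0\}\triangle\Omega(t)}|s| .
\]

\begin{theorem}[Weak-strong uniqueness and stability]\label{theo:uniqueness}
Let $\bar u$ be a classical solution on $[0,T_*]$. There is a constant $C$ such that every weak solution $(u,\theta,R,g)$ satisfies
\[
\Eh(t)+\Err(t)\leq C\exp\bigg(C\int_0^t\|M(u)\|_\infty\,dt'\bigg)\Err(0)
\]
for almost every $t\in(0,T_*)$. In particular, if $u_0=\bar u(0)$, then $u=\bar u$, $\theta=0$ and $R=0$ almost everywhere in $\T\times(0,T_*)$.
\end{theorem}

Together, the two theorems show that classical solutions are weak solutions. For example, a droplet $(\rho^2-|x|^2)_+/(2\rho)$ which fits into the torus stays at rest under every weak solution.

\subsection{On the relation to other frameworks}\label{subsec:relation}
Items iii) and iv) of Definition~\ref{def:weak}, and the use of De~Giorgi's interpolation~\cite{AGS} to obtain them together, are modelled on~\cite{HS}. Minimizing movements for~$E$ go back to Otto~\cite{Otto}. We freeze the mobility in each step instead of using a transport distance, and we use the regularity theory of Alt and Caffarelli~\cite{AC} and David and Toro~\cite{DT} for the resulting minimizers. A wetted set larger than $\{u>0\}$ also appears in Weiss's solutions of the parabolic Bernoulli problem~\cite{Weiss}. Proposition~\ref{prop:slope} is a counterpart, for nonzero angle, of the inequalities of Bernis~\cite{Bernis} and Gr\"un~\cite{Gruen2001}. The hidden energy is made small by restarting the flow, a device familiar from dissipative solutions of the Euler equations; cf.~\cite{BFH}.

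The proof of Theorem~\ref{theo:uniqueness} follows the relative energy method for interfaces~\cite{FHLS0,HL,FHLS}. Relative energy arguments for transport-type gradient flows with Cahn--Hilliard energies can be found in~\cite{LT,HHL}, and a uniqueness result in complete wetting in~\cite{John}. Our comparison fields depend on the height variable, as do the calibrations of Alberti, Bouchitt\'e and Dal~Maso~\cite{ABD}. This dependence moves the singularity of the classical pressure to the contact line of the weak solution.

We do not prove that the hidden part vanishes once classical solutions cease to exist. Nor do we prove local existence in the class of Definition~\ref{def:classical}, or treat exponents $n>2$.

\section{Existence of weak solutions}
We assume $m:=\int u_0>0$, since otherwise $u=0$ is a solution. We set
\[
\mathcal M:=\Big\{w\in H^1(\T)\colon w\geq0,\ \int w=m\Big\}.
\]
The energy is lower semicontinuous with respect to $L^2$ convergence, and its sublevel sets in~$\mathcal M$ are compact in~$L^2$.

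\subsection{The minimizing movements scheme}
Let $\kappa\in(0,1)$ and $h:=\kappa^{12}$. Given $u^-\in\mathcal M$, we define the frozen mobility
\[
a:=\kappa+\min\{M(u^-),\kappa^{-1}\}.
\]
For $w\in L^2$ with mean zero, let $\|w\|_a^2:=\int a|\nabla\phi|^2$, where $\dv(a\nabla\phi)=w$. A \emph{step of length $\tau\in(0,h]$ from $u^-$} is a minimizer $v$ of
\begin{equation}\label{eq:step}
\mathcal M\ni w\mapsto E[w]+\frac1{2\tau}\|w-u^-\|_a^2 .
\end{equation}
It exists by the direct method and satisfies $E[v]\leq E[u^-]$. Its \emph{pressure} $p\in H^1$, determined up to a constant, and its \emph{dissipation} $D$ are defined by
\begin{equation}\label{eq:pressure}
\dv(a\nabla p)=\frac{v-u^-}{\tau},\qquad D:=\int a|\nabla p|^2=\frac{\|v-u^-\|_a^2}{\tau^2}.
\end{equation}

For each $\tau$ choose a step $v_\tau$, with dissipation $D_\tau$. Let $\varphi(\tau)$ be the minimum in~\eqref{eq:step}. For $\tau<\tau'$, using each minimizer as a competitor for the other gives
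\[
\Big(\frac1{2\tau}-\frac1{2\tau'}\Big)\|v_\tau-u^-\|_a^2\leq\varphi(\tau)-\varphi(\tau')\leq\Big(\frac1{2\tau}-\frac1{2\tau'}\Big)\|v_{\tau'}-u^-\|_a^2 .
\]
Hence $\tau^2D_\tau$ is nondecreasing, $\varphi$ is locally Lipschitz, and $\varphi'=-\frac12D_\tau$ almost everywhere. Since $\varphi\leq E[u^-]$, we obtain De~Giorgi's inequality
\begin{equation}\label{eq:DeGiorgi}
E[v_h]+\frac h2D_h+\frac12\int_0^hD_\tau\,d\tau\leq E[u^-].
\end{equation}

We iterate steps of length $h$, starting from~$u_0$. For $t\in((i-1)h,ih]$, let $u^-_\kappa(t)$ and $u_\kappa(t)$ be the states after $i-1$ and $i$ steps. Let $a_\kappa(t)$, $p_\kappa(t)$ and $D_\kappa(t)$ be the mobility, pressure and dissipation of the $i$-th step. The De~Giorgi interpolant $\tilde u_\kappa(t)$ is the step of length $t-(i-1)h$ from $u_\kappa^-(t)$, and $\tilde D_\kappa(t)$ is its dissipation. Summing~\eqref{eq:DeGiorgi} yields
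\begin{equation}\label{eq:discEDI}
E[u_\kappa(T)]+\frac12\int_0^TD_\kappa+\tilde D_\kappa\,dt\leq E[u_0]\qquad\text{for all }T>0 .
\end{equation}

\subsection{Three auxiliary results}
We first prove Proposition~\ref{prop:slope}, then show that it applies to each step, and finally deduce compactness at fixed times.

\begin{proof}[Proof of Proposition~\ref{prop:slope}]
Let $\lambda>1$ and $F:=(|\nabla v|^2-\lambda)_+$. By~\eqref{eq:limsup}, $F$ is a bounded $H^1$ function with compact support in $\{v>0\}$. Put
\[
I:=\int\tfrac12|\nabla F|^2+F|D^2v|^2,\qquad J:=\int\frac{F^2|\nabla v|^2}{v^2},\qquad Q:=\int_{\{v>0\}}v^2|\nabla\Delta v|^2 .
\]
Both $I$ and $J$ are finite. Testing $\frac12\Delta|\nabla v|^2=|D^2v|^2+\nabla v\cdot\nabla\Delta v$ with~$F$ gives
\[
I=-\int F\,\nabla v\cdot\nabla\Delta v\leq J^{1/2}Q^{1/2}.
\]
Next we integrate by parts in $J=-\int F^2\nabla v\cdot\nabla(1/v)$. Using $F^{1/2}\leq|\nabla v|$, we find
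\begin{align*}
J=\int\frac{2F\nabla F\cdot\nabla v+F^2\Delta v}{v}
&\leq J^{1/2}\big(2\|\nabla F\|_2+\sqrt d\,\|F^{1/2}D^2v\|_2\big)\\
&\leq J^{1/2}\big((d+8)I\big)^{1/2}.
\end{align*}
Thus $J\leq(d+8)I$ and $I\leq(d+8)Q$. As $|\nabla v|\geq1$ where $F>0$, the claim follows by letting $\lambda\downarrow1$.
\end{proof}

Write $E[w;O]$ for the energy in a set~$O$. A nonnegative function $v\in H^1$ is an \emph{almost minimizer} if there is a constant $C$ such that
\begin{equation}\label{eq:almost}
E[v;B_\rho]\leq(1+C\rho)E[w;B_\rho]
\end{equation}
for all balls $B_\rho$ of sufficiently small radius~$\rho$ and all $w\in v+H^1_0(B_\rho)$. We use the theorem of David and Toro~\cite{DT} that almost minimizers are locally Lipschitz. The blow-up argument in the next proof is adapted from~\cite{AC}.

\begin{lemma}[Properties of a step]\label{lem:step}
Every step $v$ satisfies the assumptions of Proposition~\ref{prop:slope}. Moreover, for all smooth $B$,
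\begin{equation}\label{eq:EL}
\nabla\Delta v=-\nabla p\ \text{ in }\{v>0\},\qquad \delta E[v](B)=\int v\nabla p\cdot B .
\end{equation}
\end{lemma}

\begin{proof}
Constants in this proof may depend on the step.

\textit{Step 1: Lipschitz continuity.} The equation for $p$ in~\eqref{eq:pressure} is uniformly elliptic with right-hand side in~$L^6$. Since $6>d/2$, the pressure is bounded. Expanding the square in~\eqref{eq:step}, we get for all $w\in\mathcal M$
\begin{equation}\label{eq:compare}
\begin{aligned}
E[v]&\leq E[w]-\int p\,(w-v)+\frac{\|w-v\|_a^2}{2\tau}\\
&\leq E[w]+C\|w-v\|_1+C\|w-v\|_2^2 .
\end{aligned}
\end{equation}
To prove~\eqref{eq:almost} we may assume $w\geq0$ and $E[w;B_\rho]\leq E[v;B_\rho]$. Poincar\'e's inequality gives $\|w-v\|_2^2\leq C\rho^2E[v;B_\rho]$. The set $\{w\neq v\}$ has measure at most $4E[v;B_\rho]$, so also $\|w-v\|_1\leq C\rho E[v;B_\rho]$. For small~$\rho$, the number $\lambda:=m/\int w$ therefore satisfies $|\lambda-1|\leq C\rho E[v;B_\rho]$. Inserting $\lambda w\in\mathcal M$ into~\eqref{eq:compare} yields
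\[
E[v;B_\rho]\leq E[w;B_\rho]+C\rho E[v;B_\rho].
\]
So $v$ is an almost minimizer, and hence Lipschitz.

\textit{Step 2: Euler--Lagrange equations.} Variations with mean zero and compact support in $\{v>0\}$ show that $\Delta v+p$ is constant in this set. Thus $\Delta v$ is bounded there, $v\in H^3_{\mathrm{loc}}(\{v>0\})$, and the first identity in~\eqref{eq:EL} holds. The mass preserving variation of $v$ along~$B$ is differentiable in~$L^2$ with derivative $-\dv(vB)$. Inserting it into the first line of~\eqref{eq:compare} gives the second identity.

\textit{Step 3: The slope at the free boundary.} Let $\ell<\infty$ be the left-hand side of~\eqref{eq:limsup}, and assume $\ell>0$. Choose points $x_k$ along which it is attained, and zeros $y_k$ of~$v$ nearest to~$x_k$. Put $\rho_k:=|x_k-y_k|$ and $v_k:=v(y_k+\rho_k\,\cdot)/\rho_k$. Along a subsequence, $(x_k-y_k)/\rho_k\to e$, and $v_k$ converges locally uniformly to a Lipschitz function $v_\infty\geq0$ with $v_\infty(0)=0$.

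We have $|\Delta v_k|\leq C\rho_k$ in $\{v_k>0\}$. Hence $v_\infty$ is harmonic in $\{v_\infty>0\}$ and in~$B_1(e)$, and the gradients converge locally uniformly in these sets. In $B_1(e)$ we thus have $|\nabla v_\infty|\leq\ell$, with equality at~$e$. By the strong maximum principle $v_\infty$ is affine in this ball, so it equals $\ell\,x\cdot e$ there. By analyticity, $v_\infty=\ell\,x\cdot e$ in the whole half-space $\{x\cdot e>0\}$.

Next, $v_\infty$ minimizes the energy. Let $w\geq0$ be Lipschitz and equal to $v_\infty$ outside a compact subset of a ball~$O$. Let $\eta\in C_c^\infty(O;[0,1])$ equal one on this subset. Use $w+(1-\eta)(v_k-v_\infty)$ as a competitor in the rescaled form of~\eqref{eq:almost}. Its positivity set lies in $\{w>0\}\cup\{\eta<1\}$. When the Dirichlet integrals are expanded, the mixed terms tend to zero, and the term $(1-\eta)^2|\nabla(v_k-v_\infty)|^2$ on the right is dominated by $|\nabla(v_k-v_\infty)|^2$ on the left. We obtain
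\[
E[v_\infty;O]\leq E[w;O]+\tfrac12|O\cap\{\eta<1\}|,
\]
and the last term can be made arbitrarily small.

Finally, let $w_\sigma:=\ell(x\cdot e+\sigma\phi)_+$ with $\sigma\geq0$ and $0\leq\phi\in C_c^\infty(O)$. The energies of $\max\{v_\infty,w_\sigma\}$ and $\min\{v_\infty,w_\sigma\}$ add up to $E[v_\infty;O]+E[w_\sigma;O]$. The maximum is a competitor for~$v_\infty$, and the minimum equals $w_0$ in the half-space. Therefore
\begin{align*}
E[w_0;O]&\leq E[\min\{v_\infty,w_\sigma\};O]\leq E[w_\sigma;O]\\
&=E[w_0;O]+\frac\sigma2(1-\ell^2)\int_{\{x\cdot e=0\}}\phi\,d\mathcal H^{d-1}+o(\sigma).
\end{align*}
This gives $\ell\leq1$.
\end{proof}

\begin{lemma}[Compactness at bounded dissipation]\label{lem:compact}
Let $\kappa\to0$ along a sequence, whose index we suppress. Let $v$ be a step from~$u^-$, with mobility~$a$ and pressure~$p$. Assume that $u^-$ is itself a step, that both steps have dissipation at most~$\Lambda$, that $E[u^-]\leq E[u_0]$, and that $u^-\to u_*$ in~$L^2$. Then:
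\begin{itemize}[leftmargin=0.8cm]
\item[a)] $\|v-u^-\|_\infty=o(\sqrt\kappa)$, both $v$ and $u^-$ converge uniformly to~$u_*$, and $a=\kappa+M(u^-)$ for small~$\kappa$.
\item[b)] With $C$ independent of~$\Lambda$, for small $\kappa$,
\[
\|v\|_{W^{1,4}}^3+\bigg(\|v\nabla p\|_2^2+\int_{\{v>0\}}\frac{F_v^2}{v^2}\bigg)^{3/4}\leq C(1+\Lambda).
\]
\item[c)] With $P:=\{u_*>0\}$, we have $v\rightharpoonup u_*$ in $H^3_{\mathrm{loc}}(P)$, $\nabla v\to\nabla u_*$ in $L^2(P)$, and $F_v\to0$ in $L^2(\T\setminus P)$.
\item[d)] $\liminf\int_Pa|\nabla p|^2\geq\mathcal D[u_*]$, and weakly in $L^2(\T)$
\[
a\nabla p\rightharpoonup-\one_PM(u_*)\nabla\Delta u_*,\qquad \one_P\,v\nabla p\rightharpoonup-\one_P\,u_*\nabla\Delta u_* .
\]
\end{itemize}
\end{lemma}

\begin{proof}
Let $N:=1+\|v\|_{W^{1,4}}$. Since $d\leq3$, we have $\|v\|_{C^{1/4}}\leq CN$. Note that $\|F_v\|_1\leq2E[u_0]$. Poincar\'e's inequality for~$F_v$, together with \eqref{eq:slope} and~\eqref{eq:EL}, therefore gives
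\begin{equation}\label{eq:N}
N^4\leq C\big(1+\|v\nabla p\|_2^2\big).
\end{equation}
We use this estimate three times.

First, $a\geq\kappa$ implies $\|v\nabla p\|_2^2\leq CN^2\Lambda/\kappa$. Hence $\|v\|_{C^{1/4}}\leq C_\Lambda\kappa^{-1/2}$, and the same bound holds for~$u^-$. Moreover, $\|v-u^-\|_{H^{-1}}\leq h\|a\nabla p\|_2\leq C_\Lambda h\kappa^{-1/2}$. Mollifying at the scale $\sigma=h^{4/11}$, we get
\[
\|v-u^-\|_\infty\leq C_\Lambda\kappa^{-1/2}\big(\sigma^{1/4}+\sigma^{-5/2}h\big)\leq C_\Lambda\kappa^{1/2+1/11}.
\]
In particular, $v^2\leq2(u^-)^2+2\kappa$ for small~$\kappa$.

Second, $M(z)\geq\min\{z^2,1\}$ now implies $\min\{v^2,1\}\leq2a$. Thus $\|v\nabla p\|_2^2\leq CN^2\Lambda$, and $N$ is bounded by~\eqref{eq:N}. This proves~a).

Third, $z^2\leq\max\{1,z\}M(z)$ together with~a) gives $v^2\leq CNa$. Hence $\|v\nabla p\|_2^2\leq CN\Lambda$, and b) follows from~\eqref{eq:N} and~\eqref{eq:slope}.

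On a compact subset of~$P$, both $v$ and $a$ are eventually bounded from below, so $\nabla\Delta v=-\nabla p$ is bounded in~$L^2$ there. Interior elliptic estimates give the weak convergence in $H^3_{\mathrm{loc}}(P)$. Together with the $L^4$ bound, this yields the strong convergence of $\nabla v$ in~$L^2(P)$. The last claim in~c) follows from~b), because $v\to0$ uniformly outside~$P$.

For $\sigma>0$, the assertions in~d) hold on $\{u_*>\sigma\}$ by a) and~c). On the remaining sets we have
\[
\int_{\{u_*\leq\sigma\}}|a\nabla p|^2\leq\big(M(\sigma)+o(1)\big)\Lambda,\qquad
\int_{\{0<u_*\leq\sigma\}}|v\nabla p|\leq C_\Lambda\big|\{0<u_*\leq\sigma\}\big|^{1/2}.
\]
Both $a\nabla p$ and $v\nabla p$ are bounded in~$L^2$, so letting $\sigma\downarrow0$ proves~d).
\end{proof}

\subsection{Proof of Theorem~\ref{theo:existence}}
We pass to subsequences of $\kappa\to0$ without relabeling. Convergence in the time variable is understood on bounded intervals.

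\textit{Step 1: Compactness of the height.} By~\eqref{eq:discEDI}, all states are bounded in $H^1\subset L^6$, so $a_\kappa$ is bounded in~$L^2$. The flux $j_\kappa:=-a_\kappa\nabla p_\kappa$ thus satisfies $\|j_\kappa\|_{4/3}^2\leq CD_\kappa$. The piecewise affine interpolant $\hat u_\kappa$ of the states solves $\p_t\hat u_\kappa+\dv j_\kappa=0$. Consequently it is uniformly $\frac12$-H\"older continuous in time with values in the dual of~$W^{1,4}$. By the Arzel\`a--Ascoli theorem and the compact embedding $H^1\subset L^2$, there is
\[
u\in L^\infty(0,\infty;H^1)\cap C([0,\infty);L^2),\qquad u\geq0,\quad u(0)=u_0,
\]
such that $\hat u_\kappa$, $u_\kappa$ and $u_\kappa^-$ converge to~$u$ in~$L^2$, locally uniformly in time.

\textit{Step 2: Times of bounded dissipation.} Extend $D_\kappa$ by zero to nonpositive times, and set
\[
\Lambda_\kappa(t):=D_\kappa(t)+\tilde D_\kappa(t)+D_\kappa(t-h).
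\]
Then $\int_0^\infty\Lambda_\kappa\,dt\leq4E[u_0]$. Fix $t>0$. Along any subsequence on which $\Lambda_\kappa(t)$ is bounded, Lemma~\ref{lem:compact} applies with $u_*=u(t)$, both to $v=u_\kappa(t)$ and to $v=\tilde u_\kappa(t)$.

By Fatou's lemma, $\liminf\Lambda_\kappa$ is integrable. Hence, for almost every~$t$, the function $u(t)$ is continuous and lies in $H^3_{\mathrm{loc}}(\{u(t)>0\})$. Furthermore, $\mathcal D[u]$ is integrable and~\eqref{eq:extra} holds. In particular, $\|M(u)\|_\infty$ is locally integrable. Here $\one_{\{u>0\}}\nabla\Delta u$ is jointly measurable, since on $\{u>0\}$ it is an almost everywhere limit of derivatives of spatial mollifications of~$u$.

We will repeatedly use the following observation.
\begin{itemize}[leftmargin=0.8cm]
\item[$(*)$] Let $\phi_\kappa$ be measurable functions of time. Suppose that, for almost every~$t$, we have $\phi_\kappa(t)\to0$ along every subsequence on which $\Lambda_\kappa(t)$ is bounded. Then $\phi_\kappa\to0$ in measure.
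\end{itemize}
Indeed, $\phi_\kappa\one_{\{\Lambda_\kappa\leq\Lambda\}}\to0$ almost everywhere for each~$\Lambda$, while $|\{\Lambda_\kappa>\Lambda\}|\leq4E[u_0]/\Lambda$.

\textit{Step 3: The equation.} Let $j:=\one_{\{u>0\}}M(u)\nabla\Delta u$, and let $\zeta$ be a test function. By Lemma~\ref{lem:compact}\,d) and~$(*)$, $\int j_\kappa\cdot\nabla\zeta$ converges to $\int j\cdot\nabla\zeta$ in measure. The sequence is bounded in $L^2(dt)$, so it converges in $L^1(dt)$. This proves~\eqref{eq:weakPDE}.

\textit{Step 4: The hidden part.} Let $\theta$ and $R$ be weak-$*$ limits in~$L^\infty$ of
\[
\theta_\kappa:=\one_{\{u=0\}}\one_{\{u_\kappa>0\}},\qquad
R_\kappa:=\one_{\{u=0\}}\frac{\nabla u_\kappa\otimes\nabla u_\kappa}{\max\{1,|\nabla u_\kappa|^2\}} .
\]
Then $R\geq0$ and $\tr R\leq\theta\leq\one_{\{u=0\}}$. On $\{u=0\}$, the matrix $\nabla u_\kappa\otimes\nabla u_\kappa-R_\kappa$ has norm~$F_{u_\kappa}$. Lemma~\ref{lem:compact}, $(*)$ and the energy bound therefore show that, in $L^1$ of space and time,
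\[
\nabla u_\kappa\otimes\nabla u_\kappa-\nabla u\otimes\nabla u-R_\kappa\to0,\qquad
\one_{\{u_\kappa>0\}}-\one_{\{u>0\}}-\theta_\kappa\to0 .
\]
Also $u_\kappa\nabla u_\kappa\rightharpoonup u\nabla u$ in~$L^1$. It follows that, weakly in $L^1(dt)$, the energy $E[u_\kappa]$ converges to $E[u]+\Eh$, and $\delta E[u_\kappa](B)$ converges to the left-hand side of~\eqref{eq:weakAngle}.

\textit{Step 5: The contact angle condition.} Set
\[
g_\kappa:=-\one_{\{u=0\}}\min\{u_\kappa,\sqrt{a_\kappa}\}\nabla p_\kappa .
\]
This field vanishes where $\theta_\kappa=0$, and
\begin{equation}\label{eq:split}
\int_{\{u>0\}}a_\kappa|\nabla p_\kappa|^2+\|g_\kappa\|_2^2\leq D_\kappa .
\end{equation}
Let $\hat g$ be a weak $L^2$ limit of $g_\kappa$. For every bounded vector field~$Y$ we have $2g_\kappa\cdot Y-\theta_\kappa|Y|^2\leq|g_\kappa|^2$. We integrate, pass to the limit and optimize over~$Y$. This shows that $\hat g=\sqrt\theta\,g$ for some $g\in L^2$ such that
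\begin{equation}\label{eq:lscg}
\int_0^T\|g\|_2^2\,dt\leq\liminf\int_0^T\|g_\kappa\|_2^2\,dt\qquad\text{for all }T>0 .
\end{equation}

Consider a time $t$ and a subsequence on which $\Lambda_\kappa(t)$ is bounded. By Lemma~\ref{lem:compact}\,a), uniformly on $\{u(t)=0\}$ we have $u_\kappa^-\to0$ and
\[
u_\kappa\leq u_\kappa^-+o(\sqrt\kappa)\leq\big((u_\kappa^-)^{1-n/2}+o(1)\big)\sqrt{a_\kappa},
\]
where the power is read as $1$ if $n=2$. Hence $\|g_\kappa+\one_{\{u=0\}}u_\kappa\nabla p_\kappa\|_2\to0$. If $n<2$, we even have $\|g_\kappa\|_2\to0$. In that case $(*)$ gives $\hat g=0$, and we take $g=0$.

For smooth $B$, it now follows from~\eqref{eq:EL}, Lemma~\ref{lem:compact}\,d) and~$(*)$ that
\[
\delta E[u_\kappa](B)+\int_{\{u>0\}}u\nabla\Delta u\cdot B+\int g_\kappa\cdot B\to0\qquad\text{in measure}.
\]
The first term is uniformly bounded by~\eqref{eq:firstVar}, the second is a fixed locally integrable function, and the third is bounded in $L^2(dt)$. So the convergence holds in $L^1(dt)$. With Step~4 we obtain~\eqref{eq:weakAngle} for almost every~$t$. As $C^2$ is separable, the null set can be chosen independently of~$B$.

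\textit{Step 6: Sharp energy dissipation.} By Lemma~\ref{lem:compact}\,d) and~$(*)$, the functions
\[
\Big(\mathcal D[u]-\int_{\{u>0\}}a_\kappa|\nabla p_\kappa|^2\Big)_+\qquad\text{and}\qquad\big(\mathcal D[u]-\tilde D_\kappa\big)_+
\]
tend to zero in measure, and hence in $L^1(dt)$ by dominated convergence. With \eqref{eq:split} and~\eqref{eq:lscg}, this gives
\[
\liminf\frac12\int_0^TD_\kappa+\tilde D_\kappa\,dt\geq\int_0^T\mathcal D[u]+\frac12\|g\|_2^2\,dt .
\]
We multiply~\eqref{eq:discEDI} by a nonnegative test function of~$T$ and integrate. Step~4 and Fatou's lemma then yield~\eqref{eq:EDI}. Thus $(u,\theta,R,g)$ is a weak solution.

\textit{Step 7: Smallness of the hidden energy.} Let $t_1$ be the essential infimum of $\{t\colon\Eh(t)>\varepsilon\}$. If $t_1=\infty$, we are done. Otherwise, there are times converging to~$t_1$ at which $\Eh>\varepsilon$ and~\eqref{eq:EDI} holds. By lower semicontinuity of~$E$,
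\[
E[u(t_1)]+\int_0^{t_1}\mathcal D[u]+\frac12\|g\|_2^2\,dt\leq E[u_0]-\varepsilon .
\]
For $t>t_1$, we replace the solution by one constructed as above from the datum~$u(t_1)$. By the last inequality, the concatenation is a weak solution. It satisfies~\eqref{eq:extra}, and $\Eh\leq\varepsilon$ almost everywhere on $(0,t_1)$. We repeat the procedure with the new piece. Each repetition lowers the energy of the datum by at least~$\varepsilon$, so the process stops after finitely many repetitions.
\qed

\section{Uniqueness of classical solutions among weak solutions}
In this section, constants depend only on $M$, on the classical solution and on the choice of~$U$. Note that $|U|$ is comparable to~$|s|$. We decrease $r$ so that $\frac12\leq\p_sU\leq2$ in the collar, and we fix $z_0\in(0,r/4)$ such that
\[
\{|U|\leq3z_0\}\subset\{|s|<r/2\}.
\]

\subsection{Extending the classical solution off its graph}
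Let $\cZ^\mu$ be the class of smooth functions $\phi(x,z,t)$ on $\T\times(0,\infty)\times[0,T_*]$ such that $z^{-\mu}(z\p_z)^k\p_{x,t}^\alpha\phi$ is bounded on $\{z\leq1\}$ for all $k$ and~$\alpha$. Functions in this class are singular only at $z=0$, and not on the classical contact line.

\begin{lemma}[Comparison fields]\label{lem:calibration}
There are a vector field $B(x,t)$, a function $\gamma(x,t)$, a vector field $q(x,z,t)$ and an antisymmetric matrix field $A(x,z,t)$ with the following properties.
\begin{itemize}[leftmargin=0.8cm]
\item[i)] $B(\cdot,t)$ is bounded in $C^1\cap H^2$, and $|\p_tU+\dv(UB)|\leq CU_-$.
\item[ii)] $\gamma$ is smooth, takes values in $[0,1]$ and is supported in the collar. It satisfies $\gamma=1$ on $\{0\leq s\leq r/2\}$ and $\gamma<1$ on $\{s<0\}$.
\item[iii)] $q$ and $A$ vanish for large~$z$. With $\Pi:=-\dv_xq-q\cdot\p_zq$,
\[
q-\gamma\nabla s\in\cZ^{3/4},\qquad A\in\cZ^2,\qquad\Pi\in\cZ^{-1/4},\qquad\p_z\Pi\in\cZ^{-n/2}.
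\]
\item[iv)] The residuals
\begin{align*}
\Xi&:=\p_tq+(B\cdot\nabla_x)q-z(\dv B)\p_zq+L_Bq+z\nabla\dv B,\\
\Phi&:=zB+\dv_xA+(\p_zA)q+M(z)\big(\nabla_x\Pi+(\p_z\Pi)q\big)
\end{align*}
satisfy, for $z>0$ and $s\neq0$,
\begin{equation}\label{eq:residuals}
|q-\nabla U|+|\Xi|+\frac{|\Phi|}{\sqrt{M(z)}}\leq C\,|z-U|\,|s|^{-1/4}.
\end{equation}
\end{itemize}
\end{lemma}

\begin{proof}
Below, ``smooth'' functions on the inner collar are smooth up to $s=0$.

\textit{Step 1: A regular velocity.} The velocity $\bar v$ need not be Lipschitz. We therefore split off a divergence-free part of the flux.

Let $B_0:=-\p_ts\,\nabla s$ in the collar. The operator $\p_t+B_0\cdot\nabla$ annihilates~$s$, so it preserves each class~$\cS^\mu$. Hence
\[
\varrho:=\p_t\bar u+\dv(\bar uB_0)\in s\dv B_0+\cS^{7/4}.
\]
Let $J$ be the Jacobian of the collar coordinates, so that $\dv(w\nabla s)=J^{-1}\p_s(Jw)$. Set
\[
w:=-J^{-1}\int_0^s\varrho J\,ds',\qquad B_1:=B_0+\frac w{\bar u}\nabla s .
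\]
Then $\p_t\bar u+\dv(\bar uB_1)=0$ for $0<s<r$. The function $w$ is $s^2$ times a smooth function plus an element of~$\cS^{11/4}$, and $s/\bar u\in1+\cS^{3/4}$. Thus $B_1$ is a smooth field plus an element of~$\cS^{7/4}$, and $B_1=B_0$ on~$\Gamma$.

The field $Y:=\bar u(\bar v-B_1)\in\cS^1$ is divergence-free. Write the closed $(d-1)$-form $\iota_Ydx$ on $\Gamma(t)\times(0,r)$ as $ds\wedge\alpha'+\alpha''$, where $\alpha'$ and $\alpha''$ do not contain~$ds$. Then $\p_s\alpha''=d_{\Gamma(t)}\alpha'$, and $\alpha''\to0$ as $s\to0$. Hence $\iota_Ydx=d\int_0^s\alpha'\,ds'$. In other words, $Y=\dv A_1$ for an antisymmetric matrix field $A_1\in\cS^2$.

Let $\bar A$ be the product of $A_1$ with a cutoff which equals one near~$\Gamma$ and is supported in the collar. Define $B:=\bar v-\bar u^{-1}\dv\bar A$ in~$\Omega(t)$. Near $\Gamma$ we have $B=B_1$. We extend $B$ to the complement of $\Omega(t)$ by a smooth extension of the smooth part of~$B_1$. In $\Omega(t)$ we then have
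\begin{equation}\label{eq:BA}
\p_t\bar u+\dv(\bar uB)=0,\qquad \bar uB+\dv\bar A=M(\bar u)\nabla\Delta\bar u .
\end{equation}
Moreover, $DB$ is continuous and $|D^2B|\leq C|s|^{-1/4}$. Outside $\Omega(t)$, the function $\p_tU+\dv(UB)$ is smooth up to~$\Gamma$, and it vanishes on~$\Gamma$ because $B=B_0$ there. This proves~i).

\textit{Step 2: The extension.} For $0<z<r/2$, define $X(y,z,t)\in[z/2,2z]$ by $\bar u(y+X\nu,t)=z$. We have $\log\bar u-\log s\in\cS^{3/4}$ and $s\p_s\log\bar u\geq\frac14$. So the change of variables from $\log s$ to $\log z$ and its inverse have bounded derivatives of all orders. It follows that substituting $s=X$ preserves the classes~$\cS^\mu$, and that $\p_zX\in\cS^0$.

Choose $\gamma$ as in~ii). Let $\eta(z)$ be a smooth cutoff with $\eta=1$ for $z\leq z_0$ and $\eta=0$ for $z\geq2z_0$. Let $\psi(x,z,t)$ be smooth, compactly supported in $\{s>0,\ z>0\}$, and equal to one at the points $(x,\bar u(x,t),t)$ with $\bar u\geq z_0$. For a smooth function $\phi$ on $\{s>0\}$, set
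\[
\phi^\sharp(x,z,t):=\eta\,\gamma\,\phi(y+X\nu,t)+(1-\eta)\,\psi\,\phi(x,t),
\]
where $y$ is the projection of $x$ onto~$\Gamma(t)$. Thus $\phi$ is extended from the graph of~$\bar u$ horizontally near the contact line, and vertically elsewhere. We have $\phi^\sharp(x,\bar u,t)=\phi(x,t)$ in~$\Omega(t)$, and $\phi\in\cS^\mu$ implies $\phi^\sharp\in\cZ^\mu$.

Put $q:=(\nabla\bar u)^\sharp$ and $A:=\bar A^\sharp$. Since $\nabla\bar u-\nu\in\cS^{3/4}$, the first three inclusions in~iii) hold. Taking the divergence of $q(x,\bar u)=\nabla\bar u$ gives
\begin{equation}\label{eq:Pi}
\Pi(x,\bar u)=-\Delta\bar u\qquad\text{in }\Omega(t).
\end{equation}
For $z<z_0$ we have $q=\gamma\hat q$, where $\hat q:=\nabla\bar u(y+X\nu)$ does not depend on~$s$. Evaluating~\eqref{eq:Pi} at $x':=y+X\nu$ yields
\[
\hat q\cdot\p_z\hat q=\Delta\bar u(x')-(\dv_x\hat q)(x',z).
\]
As $\nabla\Delta\bar u=\bar u\bar v/M(\bar u)\in\cS^{1-n}$, the $z$-derivative of the first term on the right belongs to~$\cS^{1-n}$. The $z$-derivative of the second term belongs to~$\cS^{-1/4}$. For $n\in[1,2]$, both classes are contained in~$\cS^{-n/2}$. Since $\Pi=-\dv_xq-\gamma^2\hat q\cdot\p_z\hat q$ for $z<z_0$, we conclude that $\p_z\Pi\in\cZ^{-n/2}$.

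\textit{Step 3: The residuals.} All three quantities in~\eqref{eq:residuals} vanish on the graph $\{z=\bar u>0\}$. For $\Xi$ this is the gradient of the first identity in~\eqref{eq:BA}. For $\Phi$ it follows from the second identity and~\eqref{eq:Pi}. Furthermore, $\Phi-zB\in\cZ^{n/2}$ by~iii). We distinguish three cases.

If $|z-U|\geq z_0$, then \eqref{eq:residuals} holds because its left-hand side is bounded by $C(1+z)|s|^{-1/4}$.

If $|z-U|<z_0$ and $z\geq2z_0$, then the segment from $(x,z)$ to $(x,U)$ lies in a fixed compact subset of $\{s>0,\ z>0\}$. All quantities are smooth there, and~\eqref{eq:residuals} follows.

In the remaining case, $z<2z_0$ and $|U|<3z_0$. We compare $(x,z)$ with the point $(x',z)$ of the graph. The points $x$ and $x'$ lie on the same normal line, at distance $|s-X|\leq2|z-U|$. The functions $q$, $\p_tq$, $\nabla_xq$, $z\p_zq$, $B$ and $\Phi/\sqrt M$ are bounded and Lipschitz in~$x$, uniformly in $z<2z_0$. The increments of $\nabla U$ and $DB$ between $x$ and~$x'$ are at most
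\[
C\bigg|\int_s^X|\sigma|^{-1/4}\,d\sigma\bigg|\leq C|s-X|\,|s|^{-1/4}.
\]
Only $z\nabla\dv B$ is left. Along the normal line, $\nabla\dv B$ is a smooth function plus a function $\beta(\sigma)$. The latter vanishes for $\sigma<0$ and satisfies $|\beta|+\sigma|\beta'|\leq C\sigma^{-1/4}$ for $\sigma>0$. We claim that
\[
z|\beta(s)-\beta(X)|\leq C|s-X|\,|s|^{-1/4}.
\]
If $|s-X|\leq X/2$, then $s$, $X$ and $z$ are comparable, and the claim follows from the bound on~$\beta'$. Otherwise $z+|s|\leq C|s-X|$, and the claim follows from $z|\beta(s)|+z|\beta(X)|\leq Cz|s|^{-1/4}+Cz^{3/4}$. This proves~\eqref{eq:residuals}.
\end{proof}

For later use we note that iii) implies, for all $z>0$,
\begin{equation}\label{eq:weights}
|\nabla_x\Pi|+|\p_z\Pi|\leq\frac C{\sqrt{M(z)}},\qquad |\dv_xA|+|\p_zA|+\frac{|A|}z\leq C\sqrt{M(z)} .
\end{equation}

\subsection{The relative energy}
Let $\mathcal P(x,z,t):=\int_0^z\Pi\,dz'$. Since $q(x,0)=\gamma\nabla s$, we have
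\[
\mathcal P=-\dv_x\int_0^zq\,dz'-\tfrac12|q|^2+\tfrac12\gamma^2 .
\]
For $0\leq u\in H^1$, the divergence of $x\mapsto\int_0^{u(x)}q(x,z)\,dz$ has integral zero. This leads to the identity
\begin{equation}\label{eq:calibration}
E[u]-\int\mathcal P(x,u)=\frac12\int_{\{u>0\}}|\nabla u-q(x,u)|^2+1-\gamma^2 .
\end{equation}
We also use the nonnegative function
\[
W(x,z,t):=z^2-2zU+\bar u^2=(z-\bar u)^2+2zU_-=(z-U)^2-U_-^2 .
\]
From now on, $q$, $\Pi$, $\mathcal P$, $A$, $\Xi$, $\Phi$ and~$W$ are evaluated at $z=u(x,t)$. The symbols $\nabla$ and $\dv$ act on the composed functions, whereas $\nabla_x$, $\p_z$ and $\p_t$ are partial derivatives. With $K:=1+z_0^{-2}$, the \emph{relative energy} is
\[
\Er:=E[u]+\Eh-\int\mathcal P-\frac12\int_{\Omega(t)}(1-\gamma^2)+K\int W,
\]
where $\Eh(0):=0$. We abbreviate $f:=u-U$ and $\mathcal N:=\{u>0\}\triangle\Omega(t)$, and we set
\[
\mathcal T:=\int_{\{u>0\}}|\nabla u-q|^2,\qquad
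\mathcal V:=\int_{\mathcal N}|s|+\int_{\{u>0\}}f^2|s|^{-1/2}.
\]

\begin{lemma}[Coercivity]\label{lem:coercive}
We have
\[
\Eh+\Err+\mathcal T+\mathcal V+\int W\leq C\Er,\qquad \Er\leq C(\Eh+\Err).
\]
\end{lemma}

\begin{proof}
Let $\mathcal O:=\int_{\{u>0\}\setminus\Omega(t)}(1-\gamma^2)$. On the set $\Omega(t)\cap\{u=0\}\cap\{\gamma<1\}$ we have $W=\bar u^2\geq z_0^2$. By~\eqref{eq:calibration} and the choice of~$K$,
\begin{equation}\label{eq:basic}
\Eh+\tfrac12\mathcal T+\tfrac12\mathcal O+\int W\leq\Er\leq\Eh+\tfrac12\mathcal T+\tfrac12\mathcal O+K\int W .
\end{equation}
For each $\sigma>0$, the function $1-\gamma^2$ is bounded from below on $\{s\leq-\sigma\}$, and $\bar u$ is bounded from below on $\{s\geq\sigma\}$. Therefore
\begin{equation}\label{eq:far}
\big|\mathcal N\cap\{|s|\geq\sigma\}\big|\leq C_\sigma\Er .
\end{equation}

Since $\nabla u=0$ almost everywhere on $\{u=0\}$, we have
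\begin{equation}\label{eq:gradW}
\nabla W=2\,\one_{\{u>0\}}f\nabla f+2\,\one_{\mathcal N}|U|\nabla U .
\end{equation}
Put $I:=\int_{\{u>0\}}|f||\nabla f|$. Integration along normal lines gives $\int W|s|^{-1/2}\leq C\|W\|_{W^{1,1}}$. Moreover, $f^2=W+\one_{\mathcal N}U^2$ on $\{u>0\}$. Hence
\begin{equation}\label{eq:V}
\mathcal V\leq C\bigg(\int W+I+\int_{\mathcal N}|s|\bigg)<\infty .
\end{equation}
Each term on the right is at most $C\Err$. Also $\mathcal O\leq C\int_{\mathcal N}|s|$, and \eqref{eq:residuals} gives $\mathcal T\leq C(\Err+\mathcal V)$. The upper bound for~$\Er$ thus follows from~\eqref{eq:basic}.

For the lower bound, we test~\eqref{eq:gradW} with $\zeta(s)\nabla s$, where $\zeta\geq0$ is supported in $(-r,r)$ and equals one on $[-r/2,r/2]$. Since $\p_sU\geq\frac12$, this and~\eqref{eq:far} give $\int_{\mathcal N}|s|\leq C(\Er+I)$. By~\eqref{eq:V}, we get $\mathcal V\leq C(\Er+I)$. On the other hand, \eqref{eq:residuals} and~\eqref{eq:far} imply, for every $\sigma>0$,
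\[
I\leq C\mathcal T+C\int_{\{u>0\}}f^2|s|^{-1/4}\leq C\sigma^{1/4}\mathcal V+C_\sigma\Er .
\]
Choosing $\sigma$ small yields $\mathcal V\leq C\Er$. Finally, $\Err\leq C(\mathcal T+\mathcal V+\int W)$ by~\eqref{eq:residuals}.
\end{proof}

\subsection{Proof of Theorem~\ref{theo:uniqueness}}
Let $j:=\one_{\{u>0\}}M(u)\nabla\Delta u$. Integrals which contain $j$, $\Pi$ or~$\Delta u$ are taken over $\{u>0\}$.

\textit{Step 1: A chain rule.} We have $\|j\|_2^2\leq\|M(u)\|_\infty\mathcal D[u]$, so $j\in L^1(0,T_*;L^2)$. We claim that, for $H=W$ and for $H=\mathcal P$,
\begin{equation}\label{eq:chain}
\int H\,\Big|_{t=0}^{t=T}=\int_0^T\bigg(\int\p_tH+\int j\cdot\nabla(\p_zH)\bigg)dt\qquad\text{for all }T\leq T_* .
\end{equation}
Suppose first that $H$ is $C^1$ and that $\p_zH$ has bounded continuous derivatives in $(x,z)$. Then \eqref{eq:chain} follows by mollifying~\eqref{eq:weakPDE} in space, since $u\in L^\infty(H^1)\cap C(L^2)$. This covers $W$ and $\mathcal P(x,z+\sigma,t)$ for $\sigma>0$. The functions $\mathcal P$ and $\p_t\mathcal P$ are bounded and continuous up to $z=0$. By~\eqref{eq:weights}, the flux term is dominated, uniformly in~$\sigma$, by the integrable function $C\sqrt{M(u)}\,|\nabla\Delta u|(1+|\nabla u|)$. So we may let $\sigma\downarrow0$.

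Combining~\eqref{eq:chain} with~\eqref{eq:EDI}, we obtain for almost every~$T$
\begin{equation}\label{eq:prelim}
\Er(T)\leq\Er(0)+\int_0^T\mathcal R\,dt,
\end{equation}
where
\begin{align*}
\mathcal R:={}&-\int j\cdot\nabla\Delta u-\frac12\|g\|_2^2-\int\p_t\mathcal P-\int j\cdot\nabla\Pi\\
&-\frac12\int_{\Omega(t)}\omega+K\int\p_tW+2K\int j\cdot\nabla f
\end{align*}
and $\omega:=\p_t(1-\gamma^2)+\dv\big((1-\gamma^2)B\big)$. Here we used that $1-\gamma^2$ vanishes for $0\leq s\leq r/2$. For the same reason, $|\omega|\leq C|s|$.

In the next three steps we fix a time at which $u$ has the regularity stated in Definition~\ref{def:weak}, $\mathcal D[u]$ and $\|g\|_2$ are finite, and~\eqref{eq:weakAngle} holds.

\textit{Step 2: Transport of the relative energy.} We claim that
\begin{equation}\label{eq:transportId}
\begin{aligned}
&\delta E[u](B)-\int\p_t\mathcal P-\int uB\cdot\nabla\Pi\\
&=\int_{\{u>0\}}\tfrac12|\nabla u-q|^2\dv B-(\nabla u-q)\cdot\big(L_B(\nabla u-q)+\Xi\big)+\tfrac12\omega .
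\end{aligned}
\end{equation}
As $u$ is bounded, both sides depend continuously on $B\in C^1\cap H^2$, with $\Xi$ and $\omega$ regarded as functions of~$B$. So it suffices to prove~\eqref{eq:transportId} for an arbitrary smooth field~$B$.

Write~\eqref{eq:calibration} for the variation $u_\tau$ at time $t+\tau$. Change variables by~$\Psi_\tau$, and differentiate at $\tau=0$ using~\eqref{eq:transport}. This is allowed because $q$, $\mathcal P$ and their derivatives $\p_t$, $\nabla_x$ and $z\p_z$ are bounded. The right-hand side of~\eqref{eq:calibration} yields the right-hand side of~\eqref{eq:transportId}. The left-hand side yields
\[
\delta E[u](B)-\int\p_t\mathcal P+B\cdot\nabla_x\mathcal P+(\mathcal P-u\Pi)\dv B .
\]
The function $\mathcal P-z\Pi$ is Lipschitz, because $z\p_z\Pi$ is bounded. Its composition with $u$ has gradient $\nabla_x\mathcal P-u\nabla\Pi$ on $\{u>0\}$, and zero elsewhere. An integration by parts completes the proof of~\eqref{eq:transportId}.

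By~\eqref{eq:residuals}, the right-hand side of~\eqref{eq:transportId} differs from $\frac12\int_{\Omega(t)}\omega$ by at most $C(\mathcal T+\mathcal V)$. The contact angle condition~\eqref{eq:weakAngle} extends to $B\in C^1\cap H^2$ by approximation, and Young's inequality turns it into
\[
-\delta E[u](B)\leq\int uB\cdot\nabla\Delta u+\frac12\|g\|_2^2+C\Eh .
\]
With Lemma~\ref{lem:coercive}, we arrive at
\begin{equation}\label{eq:estP}
-\frac12\|g\|_2^2-\int\p_t\mathcal P-\frac12\int_{\Omega(t)}\omega\leq\int uB\cdot\nabla(\Delta u+\Pi)+C\Er .
\end{equation}
For the terms containing $W$, integration by parts and Lemma~\ref{lem:calibration}\,i) give
\begin{equation}\label{eq:estW}
\begin{aligned}
\int\p_tW+2\int uB\cdot\nabla f&=-\int W\dv B-2\int u\big(\p_tU+\dv(UB)\big)\\
&\leq C\int W .
\end{aligned}
\end{equation}
Set $\phi:=\Pi-2Kf$. Inserting \eqref{eq:estP} and~\eqref{eq:estW} into the definition of~$\mathcal R$, we find
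\begin{equation}\label{eq:R1}
\mathcal R\leq-\int(j-uB)\cdot\nabla(\Delta u+\phi)+C\Er .
\end{equation}

\textit{Step 3: The divergence-free part of the flux.} The function $\Delta u+\phi$ belongs to $H^1_{\mathrm{loc}}(\{u>0\})$, and $\sqrt{M(u)}\,\nabla(\Delta u+\phi)\in L^2$ by~\eqref{eq:weights}. We claim that
\begin{equation}\label{eq:orth}
\int\dv A\cdot\nabla(\Delta u+\phi)=0 .
\end{equation}
Let $\zeta$ be smooth, with $\zeta=0$ near zero and $\zeta=1$ on $[1,\infty)$. Since $u$ is continuous, $\zeta(u/\sigma)A$ is an antisymmetric $H^1$ field with compact support in $\{u>0\}$. Hence~\eqref{eq:orth} holds with this field in place of~$A$. By~\eqref{eq:weights}, its divergence is bounded by $C\sqrt{M(u)}\,(1+|\nabla u|)$, uniformly in~$\sigma$. Dominated convergence as $\sigma\downarrow0$ proves~\eqref{eq:orth}.

\textit{Step 4: Completing the square.} Set $\hat\jmath:=uB+\dv A$, and write $M=M(u)$. By \eqref{eq:R1} and~\eqref{eq:orth},
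\begin{align*}
\mathcal R&\leq-\int\frac{|j-\hat\jmath|^2}M-\int\frac{(j-\hat\jmath)\cdot(\hat\jmath+M\nabla\phi)}M+C\Er\\
&\leq\frac14\int_{\{u>0\}}\frac{|\hat\jmath+M\nabla\phi|^2}M+C\Er .
\end{align*}
By the definition of~$\Phi$,
\[
\hat\jmath+M\nabla\phi=\Phi+\big(\p_zA+M(\p_z\Pi)\,\mathrm{Id}\big)(\nabla u-q)-2KM\nabla f .
\]
We estimate the first term by~\eqref{eq:residuals} and the second by~\eqref{eq:weights}. Together with Lemma~\ref{lem:coercive}, this gives
\[
\mathcal R\leq C\big(\mathcal V+\mathcal T+\|M(u)\|_\infty\Err+\Er\big)\leq C\big(1+\|M(u)\|_\infty\big)\Er .
\]

\textit{Step 5: Conclusion.} The function $\Er$ is essentially bounded, and $\|M(u)\|_\infty$ is integrable on $(0,T_*)$. Gronwall's lemma applied to~\eqref{eq:prelim} yields
\[
\Er(T)\leq\Er(0)\exp\bigg(C\int_0^T1+\|M(u)\|_\infty\,dt\bigg)
\]
for almost every $T\in(0,T_*)$. The theorem now follows from Lemma~\ref{lem:coercive}.
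\qed

\end{document}
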